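\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\scalar}[1]{\left\langle #1\right\rangle}
\numberwithin{equation}{section}

\title{Barycentric Brunn--Minkowski and Santal\'o inequalities beyond the Gaussian measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be an upper semicontinuous log-concave function on $\R^n\times\R$, and let $f,g\ge0$ be functions on $\R^n$ with the same barycenter. We prove that
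\[
f(x)g(y)\le H\Big(\frac{x+y}2,\scalar{x,y}\Big)^2\ \ \forall x,y
\quad\Longrightarrow\quad
\int f\int g\le\Big(\int H(z,|z|^2)\,dz\Big)^2 .
\]
No symmetry is assumed, and $f,g$ need not be log-concave. As a consequence, the geometric-mean heterovariant Brunn--Minkowski inequality of Milman--Nakamura--Tsuji for centered convex sets holds for every elliptical measure with a non-increasing log-concave generator, including the uniform measure on an ellipsoid. So do the dimensional Brunn--Minkowski inequality and the bilinear strong (B)-theorem. We also show that the functional Santal\'o inequality holds for every log-concave kernel as soon as one of the two functions is centered, which answers a question of Fradelizi--Gozlan--Sadovsky--Zugmeyer for these kernels. Finally, we obtain a barycentric Blaschke--Santal\'o inequality for arbitrary log-concave measures. The proofs rest on a sharp weighted volume bound for spacelike spheres of any codimension in a pseudo-sphere.
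\end{abstract}

\section{Introduction}

Several inequalities of Brunn--Minkowski type improve when the sets involved are origin-symmetric. For the standard Gaussian measure on $\R^n$, two well-known examples are the (B)-theorem of Cordero-Erausquin--Fradelizi--Maurey \cite{CFM} and the dimensional Brunn--Minkowski inequality of Eskenazis--Moschidis \cite{EM}. Milman--Nakamura--Tsuji \cite{MNT} recently found a common source for both. Let $\gamma_\Sigma$ be the centered Gaussian measure with covariance $\Sigma$, and write
\[
A\sharp_pB:=A^{1/2}(A^{-1/2}BA^{-1/2})^pA^{1/2}
\]
for the $p$-geometric mean of two positive definite matrices. They proved that
\begin{equation}\label{e:MNT}
\gamma_{\Sigma_1}(K)^{1-p}\gamma_{\Sigma_2}(L)^p\le
\left[\Big(\frac{1-p}{1-\lambda}\Big)^{1-p}\Big(\frac p\lambda\Big)^p\right]^n
\gamma_\Gamma((1-\lambda)K+\lambda L)
\end{equation}
whenever $p,\lambda\in(0,1)$ and $\Gamma\le\Sigma_1\sharp_p\Sigma_2$. Here the convex sets $K,L$ need not be symmetric. It is enough that their barycenters with respect to $\gamma_{\Sigma_1}$ and $\gamma_{\Sigma_2}$ vanish. See Han--Zhu \cite{HZ} and Ammari \cite{Amm} for related Gaussian results under barycenter conditions.

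The Blaschke--Santal\'o inequality has a parallel history. For even functions, its functional form holds with an arbitrary kernel (Ball \cite{Ball}, Fradelizi--Meyer \cite{FM}). With evenness replaced by a barycenter condition, it was proved for the Gaussian kernel by Artstein-Avidan--Klartag--Milman \cite{AKM} and Lehec \cite{Leh}, and for power kernels by Fradelizi--Gozlan--Sadovsky--Zugmeyer \cite{FGSZ}.

Under symmetry, the non-Gaussian theory is now well developed. Cordero-Erausquin--Rotem \cite{CR} extended the (B)-theorem and the dimensional Brunn--Minkowski inequality to rotationally invariant log-concave measures. A proof of the log-Brunn--Minkowski conjecture has been presented in \cite{OAI}, followed by a centered version in \cite{LSX}. Cordero-Erausquin's conjecture \cite{CE} that
\begin{equation}\label{e:CE}
\mu(K)\mu(K^\circ)\le\mu(B_2^n)^2
\end{equation}
for symmetric convex bodies $K$ and even log-concave measures $\mu$ has just been confirmed in \cite{WS}. That paper also proves a family of functional inequalities interpolating between \eqref{e:CE} and an earlier inequality of Klartag \cite{Kla}.

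It is then natural to ask whether the barycentric statements above depend on the Gaussian. The proof of \eqref{e:MNT} does, since it reduces the problem to Gaussian test functions. We show that the statements do not. They are special cases of one inequality, in which the Gaussian is replaced by an arbitrary log-concave function of the pair $(z,|z|^2)$.

\subsection{The barycentric Pr\'ekopa--Leindler--Santal\'o inequality}

Throughout, log-concave functions are understood to be upper semicontinuous. We say that a measurable $f:\R^n\to[0,\infty)$ \emph{has barycenter $b$} if $0<\int(1+|x|)f\,dx<\infty$ and $\int(x-b)f\,dx=0$.

\begin{theorem}[Barycentric Pr\'ekopa--Leindler--Santal\'o Inequality]\label{t:main}
Let $H:\R^n\times\R\to[0,\infty)$ be log-concave, and let $f,g:\R^n\to[0,\infty)$ have the same barycenter. If
\begin{equation}\label{e:hyp}
f(x)g(y)\le H\Big(\frac{x+y}2,\scalar{x,y}\Big)^2\qquad\forall x,y\in\R^n,
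\end{equation}
then
\begin{equation}\label{e:main}
\int_{\R^n}f\int_{\R^n}g\le\Big(\int_{\R^n}H(z,|z|^2)\,dz\Big)^2 .
\end{equation}
\end{theorem}

When $H(z,t)$ does not depend on $t$, this is a case of the Pr\'ekopa--Leindler inequality. In general $\scalar{x,y}=|\frac{x+y}2|^2-|\frac{x-y}2|^2$, and the theorem says that the second term may be discarded at no cost once the barycenters agree.

\begin{remark}\label{r:linear}
The inequality is sharp for every $H$ which is non-increasing in $t$ and makes the right-hand side of \eqref{e:main} positive and finite. Indeed, $f(x)=g(x)=H(x,|x|^2)$ then satisfies \eqref{e:hyp}. We will also see that \eqref{e:main} remains true if the right-hand side of \eqref{e:hyp} is multiplied by $e^{\scalar{a_1,x-b}+\scalar{a_2,y-b}}$, where $b$ is the common barycenter and $a_1,a_2\in\R^n$ are arbitrary.
\end{remark}

\subsection{The heterovariant Brunn--Minkowski inequality for elliptical measures}

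Let $\mathcal P_n$ denote the set of positive definite $n\times n$ matrices. Fix a non-increasing log-concave function $\rho$ on $[0,\infty)$ with $\int_{\R^n}\rho(|x|^2)\,dx=1$, and define
\[
d\mu_\Sigma:=(\det\Sigma)^{-1/2}\rho\big(\scalar{\Sigma^{-1}x,x}\big)\,dx,\qquad\Sigma\in\mathcal P_n .
\]
Besides the Gaussian, examples of $\mu_{\Id}$ include the uniform measure on a centered ball and the densities proportional to $e^{-|x|^r}$ with $r\ge2$, or to $(1-|x|^2)_+^r$ with $r>0$.

\begin{theorem}[Heterovariant Elliptical Brunn--Minkowski Inequality]\label{t:BM}
Let $p,\lambda\in(0,1)$, and let $\Sigma_1,\Sigma_2,\Gamma\in\mathcal P_n$ satisfy $\Gamma\le\Sigma_1\sharp_p\Sigma_2$. For all convex sets $K,L\subset\R^n$ with $\int_Kx\,d\mu_{\Sigma_1}=\int_Lx\,d\mu_{\Sigma_2}=0$,
\[
\mu_{\Sigma_1}(K)^{1-p}\mu_{\Sigma_2}(L)^p\le
\left[\Big(\frac{1-p}{1-\lambda}\Big)^{1-p}\Big(\frac p\lambda\Big)^p\right]^n
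\mu_\Gamma((1-\lambda)K+\lambda L).
\]
\end{theorem}

The Gaussian case is \eqref{e:MNT}, which thus receives a new proof. When $\Gamma=\Sigma_1\sharp_p\Sigma_2$, centered balls of radii $\frac{1-p}{1-\lambda}\eps$ and $\frac p\lambda\eps$ with $\eps\to0$ show that the constant is optimal. The deductions made in \cite{MNT} now apply to all of these measures.

\begin{corollary}[Dimensional Brunn--Minkowski inequality and bilinear (B)-theorem]
Let $\mu=\mu_{\Id}$, let $\lambda\in(0,1)$, and let $K,L\subset\R^n$ be convex sets of positive measure.
\begin{enumerate}
\item If $\int_Kx\,d\mu=\int_Lx\,d\mu=0$, then
\[
(1-\lambda)\mu(K)^{1/n}+\lambda\mu(L)^{1/n}\le\mu((1-\lambda)K+\lambda L)^{1/n}.
\]
\item If $A,B\in\mathcal P_n$ and $\int_{A^{1/2}K}x\,d\mu=\int_{B^{1/2}L}x\,d\mu=0$, then
\[
\mu(A^{1/2}K)^{1-\lambda}\mu(B^{1/2}L)^\lambda\le\mu\big((A\sharp_\lambda B)^{1/2}((1-\lambda)K+\lambda L)\big).
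\]
\end{enumerate}
\end{corollary}
\begin{proof}
For the first claim, let all three matrices be $\Id$ and choose $p$ so that $\frac p{1-p}=\frac{\lambda\mu(L)^{1/n}}{(1-\lambda)\mu(K)^{1/n}}$. For the second, take $p=\lambda$, $\Sigma_1=A^{-1}$, $\Sigma_2=B^{-1}$ and $\Gamma=(A\sharp_\lambda B)^{-1}$.
\end{proof}

\subsection{Santal\'o inequalities without symmetry}

Fradelizi--Gozlan--Sadovsky--Zugmeyer \cite[Section 1]{FGSZ} asked for which kernels $\rho$ the functional Santal\'o inequality holds under the sole assumption that one function has its barycenter at the origin. They observed that the answer depends on $\rho$, and proved it for $\rho(t)=(1-st)_+^{1/(2s)}$ with $s>0$. The limit $s\to0$ is Lehec's theorem. In fact log-concavity of $\rho$ suffices.

\begin{theorem}[Centered Santal\'o inequality for log-concave kernels]\label{t:San}
Let $\rho:\R\to[0,\infty)$ be log-concave. Let $f,g:\R^n\to[0,\infty)$ be measurable, and assume that $f$ has barycenter $0$. If $f(x)g(y)\le\rho(\scalar{x,y})^2$ for all $x,y$, then
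\[
\int_{\R^n}f\int_{\R^n}g\le\Big(\int_{\R^n}\rho(|z|^2)\,dz\Big)^2 .
\]
\end{theorem}

For $\rho=\mathbf 1_{(-\infty,1]}$ this contains the classical Blaschke--Santal\'o inequality for general convex bodies. Letting $H$ depend on both variables gives a weighted inequality.

\begin{corollary}[Barycentric weighted Blaschke--Santal\'o inequality]\label{c:weighted}
Let $\mu$ be any measure on $\R^n$ with a log-concave density. Let $K,L$ be convex bodies of positive measure with the same $\mu$-barycenter, and assume that $\scalar{x,y}\le1$ on $K\times L$. Then
\[
\mu(K)\mu(L)\le\mu\Big(B_2^n\cap\frac{K+L}2\Big)^2 .
\]
\end{corollary}
\begin{proof}
If $h$ is the density of $\mu$, apply Theorem \ref{t:main} to $f=h\mathbf 1_K$, $g=h\mathbf 1_L$ and $H(z,t)=h(z)\mathbf 1_{(K+L)/2}(z)\mathbf 1_{\{t\le1\}}$.
\end{proof}

In particular, \eqref{e:CE} holds whenever $K$ and $K^\circ$ have the same $\mu$-barycenter. This is automatic if $K$ and $\mu$ are invariant under a subgroup of $O(n)$ which fixes no non-zero vector. The case of the group $\{\pm\Id\}$ is the theorem of \cite{WS}, and we claim no novelty for it. We do not know whether, for even $\mu$, it is enough in \eqref{e:CE} to center $K$ alone.

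\subsection{Spacelike spheres}

All of the above follows from one geometric statement. For $d,m\ge1$, write points of $\R^{d+1}\times\R^m$ as $X=(z,q)$, and set
\[
[X,X']:=\scalar{z,z'}-\scalar{q,q'},\qquad \mathcal S:=\{X:[X,X]=1\}.
\]
For $X,X'\in\mathcal S$, let
\[
D(X,X'):=1-[X,X']=\tfrac12[X-X',X-X'].
\]
A \emph{spacelike sphere} is a smooth closed $d$-dimensional submanifold $M\subset\mathcal S$ on which $[\cdot,\cdot]$ induces a Riemannian metric, and such that $D(X,X')>0$ for all distinct $X,X'\in M$. The simplest example is the round sphere $\Sp^d\times\{0\}$.

\begin{theorem}[Weighted volume of spacelike spheres]\label{t:sphere}
For every spacelike sphere $M$ and every convex function $V:\R^{d+1}\to\R$,
\[
\inf_{\xi\in\R^m}\int_Me^{-V(z)+\scalar{\xi,q}}\,d\vol\le\int_{\Sp^d}e^{-V(\theta)}\,d\theta .
\]
In particular, if $\int_Mq\,e^{-V}d\vol=0$, then $\int_Me^{-V}d\vol\le\int_{\Sp^d}e^{-V}d\theta$.
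\end{theorem}

The connection with Theorem \ref{t:main} is that the graph of a Brenier map is spacelike in the coordinates $\frac{x+y}2$ and $\frac{x-y}2$, and its volume with the weight $\sqrt{f(x)g(y)}$ is $(\int f\int g)^{1/2}$. This pseudo-Riemannian view of optimal transport is due to Kim--McCann--Warren \cite{KMW}.

To prove Theorem \ref{t:sphere}, we first deform $M$ to a critical point by a weighted mean curvature flow. This uses the favorable sign of Simons' identity for spacelike submanifolds, as in Li--Salavessa \cite{LS}. The main step is then a sharp Poincar\'e inequality on the critical submanifold, which forces $q$ to be small. On the round sphere, inequalities of this type are due to Kolesnikov--Milman \cite{KM}, and they are the key tool in \cite{CR}. Their proof uses the convex domain bounded by the sphere, which is not available here. Instead we transport the positive part of a function to its negative part for the cost $\log D$. Up to sign, this is the analogue of the reflector antenna cost \cite{Loe}. The argument may be viewed as an integrated form of a two-point maximum principle in the spirit of Andrews--Clutterbuck \cite{AC}. We do not use the results of \cite{MNT,OAI,LSX,WS}.

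\medskip
Section \ref{s:prelim} collects elementary facts on spacelike spheres and barycenters. Section \ref{s:poincare} proves the Poincar\'e inequality, and Section \ref{s:sphere} proves Theorem \ref{t:sphere}. Theorems \ref{t:main}, \ref{t:BM} and \ref{t:San} are deduced in Section \ref{s:proofs}.

\section{Preliminaries}\label{s:prelim}

\subsection{Geometry of spacelike spheres}

Let $M$ be a spacelike sphere and $X\in M$. The subspace $\R X\oplus T_XM$ is positive definite and has dimension $d+1$. Its orthogonal complement $N_XM$, the normal space of $M$ in $\mathcal S$, is therefore negative definite. We write $\|N\|^2=-[N,N]$ for normal vectors, and use $\top$ and $\perp$ for the projections onto $T_XM$ and $N_XM$.

\begin{lemma}\label{l:graph}
The spacelike spheres are exactly those smooth graphs
\[
\big\{\big(\sqrt{1+|q(\theta)|^2}\,\theta,\ q(\theta)\big):\theta\in\Sp^d\big\}
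\]
whose induced metric is positive definite. On such a graph, $d\vol\le|z|^d\,d\theta$.
\end{lemma}
\begin{proof}
On $\mathcal S$, put $\theta=z/|z|\in\Sp^d$ and $u=(1,q)/|z|\in\Sp^m$. Then
\[
D(X,X')=|z||z'|\big(\scalar{u,u'}-\scalar{\theta,\theta'}\big),\qquad [dX,dX]=|z|^2\big(|d\theta|^2-|du|^2\big).
\]
On a spacelike sphere, $\theta$ is therefore an injective immersion, hence a diffeomorphism onto $\Sp^d$, and the volume bound follows. Conversely, if a graph has positive definite metric, then $\theta\mapsto u$ strictly decreases spherical distances. Thus $D>0$ off the diagonal.
\end{proof}

\begin{lemma}\label{l:twist}
Let $M$ be a spacelike sphere and $c:=\log D$. For each $X\in M$, the map $X'\mapsto\nabla_Xc(X,X')$ from $M\setminus\{X\}$ to $T_XM$ is injective, and the absolute value of its Jacobian determinant is at least $D(X,X')^{-d}$.
\end{lemma}
\begin{proof}
For $X_1,X_2\in M\setminus\{X\}$, let $D_i=D(X,X_i)$ and $Y_i=(X_i-[X,X_i]X)/D_i$. Then $[Y_i,X]=0$ and $\nabla_Xc(X,X_i)=-Y_i^\top$. A direct computation gives
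\[
[Y_i,Y_j]=\frac{D_i+D_j-D(X_i,X_j)}{D_iD_j}-1 .
\]
Since $N_XM$ is negative definite,
\[
|Y_1^\top-Y_2^\top|^2\ge[Y_1-Y_2,Y_1-Y_2]=\frac{[X_1-X_2,X_1-X_2]}{D_1D_2}.
\]
This proves injectivity. Letting $X_2\to X_1$ shows that all singular values of the differential at $X_1$ are at least $1/D_1$.
\end{proof}

\subsection{Adjusting a barycenter}

\begin{lemma}\label{l:trunc}
Let $f$ have barycenter $b$, and let $\eps\in(0,1/3)$. For every $b'$ sufficiently close to $b$, there is a bounded, compactly supported function $0\le\tilde f\le f$ with barycenter $b'$ and $\int\tilde f\ge(1-3\eps)\int f$.
\end{lemma}
\begin{proof}
Let $f_k=\min(f,k)\mathbf 1_{\{|x|\le k\}}$, and fix $j$ with $\int f_j>0$. For $k\ge j$ put
\[
\tilde f(x)=(1-\eps)f_k(x)+\scalar{a,x-b'}f_j(x),
\]
where $a$ solves the linear equation $\int(x-b')\tilde f=0$. The matrix $\int(x-b')\otimes(x-b')f_j$ is positive definite, uniformly in $b'$. Hence $a\to0$ as $k\to\infty$ and $b'\to b$. Once $|\scalar{a,x-b'}|\le\eps$ for $|x|\le j$, we have $(1-2\eps)f_k\le\tilde f\le f_k$.
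\end{proof}

\section{A Poincar\'e inequality from a two-point condition}\label{s:poincare}

\begin{proposition}\label{p:poincare}
Let $M$ be a spacelike sphere, $W\in C^\infty(M)$, $d\nu=e^{-W}d\vol$ and $\mathcal L=\Delta-\scalar{\nabla W,\nabla\,\cdot\,}$. Suppose that a continuous function $\beta$ on $M$ satisfies
\begin{equation}\label{e:twopoint}
\mathcal L_XD(X,X')\le d+W(X')-W(X)-\beta(X)D(X,X')\qquad\forall X,X'\in M .
\end{equation}
Then for every $u\in C^\infty(M)$ with $\int u\,d\nu=0$,
\[
\int\beta u^2\,d\nu\le\int|\nabla u|^2\,d\nu .
\]
\end{proposition}

No sign is assumed on $\beta$. On the round sphere with $W=0$, \eqref{e:twopoint} is an identity for $\beta=d$, and we recover the sharp spectral gap.

\begin{proof}
Assume that $u\not\equiv0$. We may choose arbitrarily small $s_0,s_1>0$ so that $u_0=(u-s_0)_+$ and $u_1=(-u-s_1)_+$ have the same positive integral. It is enough to prove that
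\begin{equation}\label{e:parts}
\sum_{i=0,1}\int\big(|\nabla u_i|^2-\beta u_i^2\big)\,d\nu\ge0,
\end{equation}
and then let $s_0,s_1\to0$.

The supports $\Omega_0,\Omega_1$ of $u_0,u_1$ are disjoint, so $c=\log D$ is smooth near $\Omega_0\times\Omega_1$. Let $\pi$ minimize $\int c\,d\pi$ among couplings of $u_0\nu$ and $u_1\nu$. By Kantorovich duality \cite[Theorem 5.10]{Vil}, there are potentials with
\[
\phi_0(X)=\min_{X'\in\Omega_1}\{c(X,X')-\phi_1(X')\},\qquad
\phi_1(X')=\min_{X\in\Omega_0}\{c(X,X')-\phi_0(X)\},
\]
and $\phi_0(X)+\phi_1(X')=c(X,X')$ for $\pi$-a.e.\ $(X,X')$. These formulas define $\phi_i$ on $M\setminus\Omega_{1-i}$, where it is locally semiconcave. By Alexandrov's theorem, $\nabla\phi_i$ is differentiable almost everywhere, relative to the set where it exists. For $\pi$-a.e.\ $(X,X')$, the function $c(\cdot,X')-\phi_0$ has a local minimum at $X$, so
\begin{equation}\label{e:contact}
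\nabla\phi_0(X)=\nabla_Xc(X,X'),\qquad B:=\nabla^2_Xc(X,X')-\nabla^2\phi_0(X)\ge0 .
\end{equation}

By Lemma \ref{l:twist}, the map $(X,X')\mapsto(X,\nabla_Xc(X,X'))$ is a diffeomorphism onto an open subset of $TM$. Hence $X'=T(X)$, where $T(X)$ is a smooth function of $(X,\nabla\phi_0(X))$, and $T$ is differentiable almost everywhere in the same sense. Exchanging the roles of $X$ and $X'$ shows that $T$ is injective on a set of full $u_0\nu$-measure. The change of variables formula for such maps \cite[Lemma 5.5.3]{AGS} gives
\[
|\det dT(X)|=\frac{u_0(X)e^{-W(X)}}{u_1(X')e^{-W(X')}}\qquad\pi\text{-a.e.}
\]
Differentiating the identity in \eqref{e:contact} yields $B=-\nabla_{X'}\nabla_Xc\circ dT$. Writing $D=D(X,X')$, Lemma \ref{l:twist} now gives $D^d\det B\ge|\det dT|$. Since $t\ge1+\log t$,
\[
D\tr B\ge d+\log\frac{u_0(X)}{u_1(X')}+W(X')-W(X).
\]
On the other hand, $\mathcal L_Xc+|\nabla_Xc|^2=(\mathcal L_XD)/D$. Together with \eqref{e:contact} and \eqref{e:twopoint}, this shows that $\pi$-a.e.
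\begin{equation}\label{e:pointwise}
-\big(\mathcal L\phi_0+|\nabla\phi_0|^2\big)(X)=\tr B-\frac{\mathcal L_XD}D\ge\beta(X)+\frac1D\log\frac{u_0(X)}{u_1(X')} .
\end{equation}

By semiconcavity, the singular part of the distributional Laplacian of $\phi_0$ is non-positive. Expanding $|\nabla u_0-u_0\nabla\phi_0|^2\ge0$ and integrating by parts, we get
\[
\int|\nabla u_0|^2d\nu\ge\int\Big(\scalar{\nabla(u_0^2),\nabla\phi_0}-u_0^2|\nabla\phi_0|^2\Big)d\nu
\ge-\int u_0^2\big(\mathcal L\phi_0+|\nabla\phi_0|^2\big)d\nu .
\]
Now use \eqref{e:pointwise}, the fact that $u_0\nu$ is the first marginal of $\pi$, and the inequality $a\log(a/b)\ge a-b$. This gives
\[
\int\big(|\nabla u_0|^2-\beta u_0^2\big)d\nu\ge\int\frac{u_0(X)-u_1(X')}{D(X,X')}\,d\pi .
\]
The same argument for $u_1$ gives the negative of this lower bound. Adding the two proves \eqref{e:parts}.
\end{proof}

\section{Proof of Theorem \ref{t:sphere}}\label{s:sphere}

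For a given $M$, both sides in Theorem \ref{t:sphere} are continuous under locally uniform convergence of $V$. We may therefore assume throughout this section that
\[
V(z)=V_0(z)+\frac\kappa2(|z|^2-1),
\]
where $\kappa>0$ and $V_0$ is smooth, convex and $\ell$-Lipschitz. Put $Z_0=\int_{\Sp^d}e^{-V}d\theta$ and $R=d+\ell$. Recall that $|z|^2=1+|q|^2$ on $\mathcal S$. Since $d\log r+\ell(r-1)\le R(r^2-1)$ for $r\ge1$, Lemma \ref{l:graph} shows that every spacelike sphere satisfies
\begin{equation}\label{e:crude}
\int_Me^{-V}d\vol\le C_0:=|\Sp^d|\sup_z|z|^de^{-V(z)},\qquad
\int_Me^{-V-R|q|^2}d\vol\le Z_0 .
\end{equation}

\subsection{A penalized functional}

For $\eps>0$, define
\[
\mathcal F_\eps(M):=\min_{\xi\in\R^m}\Big\{\log\int_Me^{-V(z)+\scalar{\xi,q}}d\vol+\frac\eps2|\xi|^2\Big\}.
\]
The expression in braces is uniformly convex in $\xi$, so it has a unique minimizer $\xi=\xi(M)$. Set $W(X)=V(z)-\scalar{\xi,q}$. Let $\nu$ be the probability measure on $M$ proportional to $e^{-W}d\vol$, and let $\mathcal L$ be the associated weighted Laplacian. Minimality of $\xi$ means that
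\begin{equation}\label{e:qbar}
\bar q:=\int q\,d\nu=-\eps\xi .
\end{equation}
By Jensen's inequality for $\nu$ and \eqref{e:qbar}, every continuous function $\psi$ on $M$ satisfies
\begin{equation}\label{e:gibbs}
\mathcal F_\eps(M)+\frac\eps2|\xi|^2\le\log\int_Me^{-V+\psi}d\vol-\int\psi\,d\nu .
\end{equation}

The gradient of $W$ on $\R^{d+1}\times\R^m$ with respect to $[\cdot,\cdot]$ is $\overline\nabla W=(\nabla V(z),\xi)$. Let $A$ be the second fundamental form of $M$ in $\mathcal S$, and let $\mathbf H=\tr A=\Delta X+d\cdot X$ be its mean curvature vector. Put
\begin{align}
\omega&:=d-[\overline\nabla W,X]=d-\scalar{\nabla V(z),z}+\scalar{\xi,q},\notag\\
F&:=\mathbf H+(\overline\nabla W)^\perp=\mathcal LX+\omega X+\overline\nabla W.\label{e:F}
\end{align}
We call $M$ \emph{critical} if $F\equiv0$.

\subsection{Deformation to a critical sphere}

\begin{proposition}\label{p:flow}
For every $\eps>0$ and every spacelike sphere $M_0$, there is a critical spacelike sphere $M$ with $\mathcal F_\eps(M)\ge\mathcal F_\eps(M_0)$.
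\end{proposition}
\begin{proof}
We evolve $M_0$ by $\partial_tX=F$, with $\xi=\xi(M_t)$. For the graphs of Lemma \ref{l:graph}, this is equivalent, up to tangential reparametrization, to a system
\begin{equation}\label{e:system}
\partial_tq=g^{ij}(\theta,q,\partial q)\,\partial_{ij}q+b(\theta,q,\partial q,\xi)
\end{equation}
on $\Sp^d$. Here $g^{ij}$ is the inverse of the induced metric, and $b$ is smooth on the set of spacelike $1$-jets. The principal part is scalar and elliptic. By the implicit function theorem, $\xi$ depends smoothly on $q\in C^1(\Sp^d,\R^m)$, so it is a term of lower order. The usual contraction argument in parabolic H\"older spaces gives a smooth spacelike solution on a maximal interval $[0,t_*)$. Below, $C$ denotes constants which may depend on $\eps$, $V$ and $M_0$, but not on $t$.

\emph{Monotonicity.} Since $\xi$ is a minimizer, its variation does not contribute to the derivative of $\mathcal F_\eps$. The first variation formula gives
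\begin{equation}\label{e:mono}
\frac d{dt}\mathcal F_\eps(M_t)=-\int[F,F]\,d\nu=\int\|F\|^2d\nu .
\end{equation}
By \eqref{e:gibbs} with $\psi=0$ and \eqref{e:crude}, we have $\mathcal F_\eps(M_t)+\frac\eps2|\xi|^2\le\log C_0$. Hence $|\xi|\le C$.

\emph{Height.} By \eqref{e:F},
\begin{equation}\label{e:qflow}
(\partial_t-\mathcal L)q=\omega q+\xi .
\end{equation}
Since $\omega\le C-\frac\kappa2|q|^2$, it follows that $(\partial_t-\mathcal L)|q|^2\le C-\frac\kappa2|q|^4$. The maximum principle gives $|q|\le C$.

\emph{Slope.} Let $v$ be a tangent vector and $e_1,\dots,e_d$ an orthonormal tangent frame. The variation of the metric, the Gauss equation and the chain rule give, respectively,
\begin{align*}
\tfrac12\partial_tg(v,v)&=-[F,A(v,v)],\\
\mathrm{Ric}(v,v)&=(d-1)|v|^2+[\mathbf H,A(v,v)]+\textstyle\sum_k\|A(v,e_k)\|^2,\\
\nabla^2W(v,v)&=\nabla^2V(dz(v),dz(v))+[\overline\nabla W,A(v,v)]-[\overline\nabla W,X]\,|v|^2 .
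\end{align*}
The sum of the three is at least $(\omega-1)|v|^2+\kappa|dz(v)|^2$. Moreover $|dz(v)|^2=|v|^2+|dq(v)|^2$, so the height bound gives $|d\omega(v)|\le C|dz(v)|$. Put $v_a=\nabla q_a$ and $G=\sum_{a=1}^m|v_a|^2$. Bochner's formula and \eqref{e:qflow} yield
\begin{align*}
\tfrac12(\partial_t-\mathcal L)G
&\le\sum_a\Big(\scalar{v_a,\nabla(\omega q_a)}-\big(\tfrac12\partial_tg+\mathrm{Ric}+\nabla^2W\big)(v_a,v_a)\Big)\\
&\le G+\sum_a\big(C|dz(v_a)|-\kappa|dz(v_a)|^2\big)\ \le\ G+C-\frac\kappa{2m}G^2,
\end{align*}
where the last step uses $|dz(v_a)|\ge|dq_a(v_a)|=|v_a|^2$. Thus $G\le C$. Consequently the frames $(X,e_1,\dots,e_d)$ are bounded in the Euclidean norm, and the $1$-jets of $M_t$ stay in a compact set of spacelike jets. In particular, the induced norms on $TM_t$ and $NM_t$ are uniformly equivalent to the Euclidean norm.

\emph{Curvature.} Let $A^\alpha$, $1\le\alpha\le m$, be the components of $A$ in an orthonormal normal frame. For a normal field $N$, set
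\[
\mathcal B(N)=2\sum_{\alpha,i,j}A^\alpha_{ij}(\nabla_i\nabla_jN)^\alpha-2\sum_{\alpha,\gamma}N^\gamma\tr(A^\gamma A^\alpha A^\alpha).
\]
Since $\mathcal S$ has constant curvature, the variation of $A$ and Simons' identity take the form
\begin{align*}
\partial_t\|A\|^2&=\mathcal B(F)+O(\|F\|\|A\|),\\
\Delta\|A\|^2&=\mathcal B(\mathbf H)+2\|\nabla A\|^2+2\sum_{\alpha,\gamma}\Big(\big(\tr A^\alpha A^\gamma\big)^2+|A^\alpha A^\gamma-A^\gamma A^\alpha|^2\Big)+O(\|A\|^2).
\end{align*}
See \cite[(2.4) and Section 4]{LS}; the computation of the first line given there applies to any normal velocity. The field $N=F-\mathbf H$ is the normal part of an ambient field whose derivatives are bounded along $M_t$. Hence $\|N\|\le C$ and $\|\nabla^2N\|\le C(1+\|A\|^2+\|\nabla A\|)$. Subtracting the two lines, we obtain
\[
(\partial_t-\Delta)\|A\|^2\le-2\|\nabla A\|^2-\frac2m\|A\|^4+C\big(1+\|A\|^3+\|A\|\|\nabla A\|\big)\le C-\frac1m\|A\|^4 .
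\]
Therefore $\|A\|\le C$.

\emph{Conclusion.} The system \eqref{e:system} is uniformly parabolic, and $q$, $\partial q$, $\partial^2q$ and $\partial_tq$ are uniformly bounded. By interpolation, $\partial q$ is $\frac12$-H\"older in time, and so is $\xi$. Schauder estimates then bound all spatial derivatives of $q$, uniformly for $t$ away from $0$. Hence $t_*=\infty$. Since $\mathcal F_\eps\le\log C_0$, \eqref{e:mono} provides times $t_k\to\infty$ at which $\int\|F\|^2d\nu\to0$. A subsequence of $M_{t_k}$ converges smoothly to a graph with positive definite metric and $F\equiv0$. It is a spacelike sphere by Lemma \ref{l:graph}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{t:sphere}]
Let $v(\eps)=\sup_M\mathcal F_\eps(M)$, the supremum being over all spacelike spheres. This function is non-decreasing, and $\log Z_0\le v(\eps)\le\log C_0$. It is enough to show that $\lim_{\eps\to0}v(\eps)\le\log Z_0$.

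By Proposition \ref{p:flow}, there is a critical sphere $M=M_\eps$ with $\mathcal F_\eps(M)\ge v(\eps)-\eps$. Put $\eta=\eps|\xi|^2$. For every $\xi'\in\R^m$, \eqref{e:gibbs} with $\psi=\scalar{\xi',q}$ gives
\[
\log\int_Me^{-V+\scalar{\xi',q}}d\vol+\eps|\xi'|^2\ge\mathcal F_\eps(M)+\frac\eta2-\eps\scalar{\xi,\xi'}+\eps|\xi'|^2\ge\mathcal F_\eps(M)+\frac\eta4 .
\]
Thus $\eta/4\le v(2\eps)-v(\eps)+\eps$, and so $\eta\to0$ as $\eps\to0$.

Next we verify \eqref{e:twopoint} on $M$. Since $F\equiv0$, \eqref{e:F} gives
\[
\mathcal L_XD(X,X')=\omega(X)[X,X']+[\overline\nabla W(X),X']=d+[\overline\nabla W(X),X'-X]-\omega(X)D(X,X').
\]
Since $\nabla^2V\ge\kappa\,\Id$ and $|z-z'|^2\ge2D(X,X')$,
\[
[\overline\nabla W(X),X'-X]\le W(X')-W(X)-\kappa D(X,X').
\]
Therefore Proposition \ref{p:poincare} applies with $\beta=\omega+\kappa$.

On a critical sphere, $-\mathcal Lq=\omega q+\xi$. Integrating this equation against $1$ and against $q$, and using \eqref{e:qbar}, we find
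\[
\int\omega q\,d\nu=-\xi,\qquad\sum_a\int|\nabla q_a|^2d\nu=\int\omega|q|^2d\nu-\eta .
\]
Apply Proposition \ref{p:poincare} to each $q_a-\bar q_a$ and sum. Since $\scalar{\bar q,\xi}=-\eta$ and $|\bar q|^2=\eps\eta$,
\begin{align*}
\int\omega|q|^2d\nu-\eta&\ge\int(\omega+\kappa)|q-\bar q|^2d\nu\\
&=\int\omega|q|^2d\nu-2\eta+\eps\eta\int\omega\,d\nu+\kappa\int|q|^2d\nu-\kappa\eps\eta .
\end{align*}
By the definition of $\omega$, we have $-\int\omega\,d\nu\le(\ell+\kappa)(1+\int|q|^2d\nu)+\eta$. Hence
\[
\big(\kappa-\eps\eta(\ell+\kappa)\big)\int|q|^2d\nu\le\eta+\eps\eta(\ell+2\kappa+\eta),
\]
and so $\int|q|^2d\nu\to0$ as $\eps\to0$. Finally, \eqref{e:gibbs} with $\psi=-R|q|^2$ and \eqref{e:crude} give
\[
v(\eps)-\eps\le\mathcal F_\eps(M)\le\log Z_0+R\int|q|^2d\nu\longrightarrow\log Z_0 .\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{t:main}, \ref{t:BM} and \ref{t:San}}\label{s:proofs}

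We first blow up Theorem \ref{t:sphere} at a point of the round sphere. The radial coordinate survives in the limit, and becomes the second argument of $H$.

\begin{proposition}\label{p:flat}
Let $U:\R^n\times\R\to\R$ be convex, with $U(z,t)\ge c(|z|+|t|)-C$ for some $c,C>0$. Let $\varrho$ be a bounded, compactly supported probability density on $\R^n$, and let $Q:\R^n\to\R^m$ be $1$-Lipschitz with $\int Q\varrho\,dz=0$. Put $J=\det(\Id-dQ^*dQ)^{1/2}$. Then
\begin{equation}\label{e:flat}
\int\Big(\log\frac J\varrho-U\big(z,|z|^2-|Q|^2\big)\Big)\varrho\,dz\le\log\int e^{-U(z,|z|^2)}\,dz .
\end{equation}
\end{proposition}
\begin{proof}
Replacing $Q$ by $rQ$ with $r<1$ does not decrease $J$, and the $U$-term is continuous as $r\to1$. So we may assume that $Q$ has Lipschitz constant less than $1$. Composing with the metric projection onto a large ball, we may also assume that $Q$ is bounded. Next, mollify $Q$ and subtract its $\varrho$-mean. By bounded convergence, this changes the left-hand side of \eqref{e:flat} arbitrarily little. Finally, multiply by a slowly varying cut-off which equals $1$ near the support of $\varrho$. It is thus enough to treat smooth, compactly supported $Q$ with Lipschitz constant less than $1$.

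Put $t=|z|^2-|Q(z)|^2$ and $s=1+\delta^2t$, where $\delta>0$ is so small that $s\ge1/2$ on $\R^n$. Define
\[
\Psi(z)=\frac1s\Big((2\delta z,\,1-\delta^2t),\ 2\delta Q(z)\Big)\in\R^{n+1}\times\R^m .
\]
A direct computation shows that $\Psi$ takes values in $\mathcal S$, and that
\[
D(\Psi(z),\Psi(z'))=\frac{2\delta^2}{s(z)s(z')}\Big(|z-z'|^2-|Q(z)-Q(z')|^2\Big).
\]
Outside a compact set, $\Psi$ is an inverse stereographic projection onto the round sphere, with pole $X_\infty=((0,-1),0)$. Also $D(\Psi(z),X_\infty)=2/s>0$. Hence $\Psi(\R^n)\cup\{X_\infty\}$ is a spacelike sphere, with volume element $(2\delta/s)^nJ\,dz$.

Apply Theorem \ref{t:sphere} with $d=n$ and the convex function
\[
V(w,r)=U\Big(\frac w{2\delta},\frac{1-r}{2\delta^2}\Big),\qquad(w,r)\in\R^n\times\R .
\]
Writing $s_0=1+\delta^2|z|^2$, we obtain
\[
\inf_{\xi}\int s^{-n}J\,e^{-U(z/s,\,t/s)+\scalar{\xi,Q}/s}\,dz\le I_\delta:=\int s_0^{-n}e^{-U(z/s_0,\,|z|^2/s_0)}\,dz .
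\]
The probability density $\varrho_\delta=s\varrho/\int s\varrho$ satisfies $\int(Q/s)\varrho_\delta=0$. By Jensen's inequality,
\[
\int\Big(\log\frac{s^{-n}J}{\varrho_\delta}-U(z/s,t/s)\Big)\varrho_\delta\,dz\le\log I_\delta .
\]
As $\delta\to0$, the left-hand side tends to that of \eqref{e:flat}. On $\{|z|\le1/\delta\}$, the integrand of $I_\delta$ is at most $e^{C-c|z|^2/2}$, while the complement contributes $O(\delta^{-n}e^{-c/(2\delta^2)})$. Hence $I_\delta\to\int e^{-U(z,|z|^2)}dz$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We allow the additional factor of Remark \ref{r:linear}. By Lemma \ref{l:trunc} with $b'=b$, we may assume that $f$ and $g$ are bounded and compactly supported. We may then multiply $H$ by the indicator of a large closed ball. Now $H$ is the decreasing limit of $e^{-U_k}$, where
\[
U_k(w)=\inf_{w'\in\R^{n+1}}\{-\log H(w')+k|w-w'|\}.
\]
Each $U_k$ is finite and convex, and grows linearly. By dominated convergence, it suffices to treat $H=e^{-U}$ with $U$ as in Proposition \ref{p:flat}.

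Let $\bar f=f/\int f$ and $\bar g=g/\int g$. Let $T=\nabla\psi$, with $\psi$ convex, be the Brenier map from $\bar f$ to $\bar g$, and put $P(x)=\frac12(x+T(x))$. By McCann \cite[Proposition 1.3 and Theorem 4.4]{McC}, $P$ pushes $\bar f$ forward to a density $\varrho$, and for $\bar f$-a.e.\ $x$ the Alexandrov Hessian $S=\nabla^2\psi(x)$ is positive definite and satisfies
\begin{equation}\label{e:MA}
\bar f(x)=\bar g(T(x))\det S=\varrho(P(x))\det\frac{\Id+S}2 .
\end{equation}
In particular, $\varrho$ is bounded and compactly supported.

Since $\scalar{x-x',T(x)-T(x')}\ge0$, the formula $Q(P(x))=\frac12(x-T(x))$ defines a $1$-Lipschitz map. Extend it to $\R^n$ by Kirszbraun's theorem. The barycenters of $f$ and $g$ agree, so $\int Q\varrho=0$. For $\bar f$-a.e.\ $x$, the map $Q$ is differentiable at $z=P(x)$, and $dQ(z)=(\Id-S)(\Id+S)^{-1}$. Therefore $J(z)=\sqrt{\det S}/\det\frac{\Id+S}2$, and by \eqref{e:MA},
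\[
\frac{\varrho(z)}{J(z)}=\sqrt{\bar f(x)\bar g(T(x))},\qquad|z|^2-|Q(z)|^2=\scalar{x,T(x)} .
\]
The hypothesis at the point $(x,T(x))$ now reads
\[
\frac12\log\Big(\int f\int g\Big)\le\log\frac{J(z)}{\varrho(z)}-U\big(z,|z|^2-|Q(z)|^2\big)+\frac{\scalar{a_1,x-b}+\scalar{a_2,T(x)-b}}2 .
\]
Integrate against $\bar f(x)\,dx$. The last term has mean zero, and Proposition \ref{p:flat} gives \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:San}]
By monotone convergence, we may assume that $g$ is bounded and compactly supported, with $\int g>0$. Let $b$ be its barycenter, and fix $\eps\in(0,1/3)$. For small $s>0$, Lemma \ref{l:trunc} gives $\tilde f\le f$ with barycenter $s^2b$ and $\int\tilde f\ge(1-3\eps)\int f$. The functions $\tilde f(sx)$ and $g(y/s)$ both have barycenter $sb$, and they satisfy \eqref{e:hyp} with $H(z,t)=\rho(t)$. The product of their integrals is $\int\tilde f\int g$. Apply Theorem \ref{t:main} and let $\eps\to0$.
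\end{proof}

For Theorem \ref{t:BM} we will iterate a midpoint inequality. Minkowski combinations of centered sets need not be centered, so we work with
\[
\Phi(K,\Sigma):=\inf_{\xi\in\R^n}\int_Ke^{\scalar{\xi,x}}\,d\mu_\Sigma(x)\le\mu_\Sigma(K),
\]
for convex $K$ containing $0$ in its interior. Since $\rho$ is positive near $0$ and decays at least exponentially, the infimum is attained. The minimizing $\xi$ is the one for which $\mathbf 1_Ke^{\scalar{\xi,x}}\mu_\Sigma$ has barycenter $0$. In particular, $\Phi(K,\Sigma)=\mu_\Sigma(K)$ if $\int_Kx\,d\mu_\Sigma=0$. We also have $\Phi(AK,A\Sigma A^*)=\Phi(K,\Sigma)$ for invertible $A$, and
\begin{equation}\label{e:lower}
K\supset\delta\Sigma^{1/2}B_2^n\quad\Longrightarrow\quad\Phi(K,\Sigma)\ge\mu_{\Id}(\delta B_2^n)>0 .
\end{equation}

\begin{lemma}\label{l:concave}
Let $K,L$ be convex sets containing $0$ in their interiors, and let $\Sigma_1,\Sigma_2\in\mathcal P_n$. Then
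\begin{equation}\label{e:concave}
\Phi(K,\Sigma_1)^{1-p}\Phi(L,\Sigma_2)^p\le\Phi\big((1-p)K+pL,\Sigma_1\sharp_p\Sigma_2\big)\qquad\forall p\in[0,1].
\end{equation}
Moreover, $\Phi(K,\Sigma_1)\le\Phi(K,\Sigma_2)$ whenever $\Sigma_2\le\Sigma_1$.
\end{lemma}
\begin{proof}
First let $p=1/2$. By linear invariance we may assume that $\Sigma_1\sharp_{1/2}\Sigma_2=\Id$, that is, $\Sigma_2=\Sigma_1^{-1}$. Extend $\rho$ by $\rho(t)=\rho(0)$ for $t<0$. It remains log-concave and non-increasing. Since $2\scalar{x,y}\le\scalar{\Sigma_1^{-1}x,x}+\scalar{\Sigma_1y,y}$,
\[
\frac{d\mu_{\Sigma_1}}{dx}(x)\,\frac{d\mu_{\Sigma_2}}{dy}(y)\le\rho(\scalar{x,y})^2 .
\]
Let $\xi_1,\xi_2$ be the minimizers for $\Phi(K,\Sigma_1)$ and $\Phi(L,\Sigma_2)$. Let $f$ and $g$ be the densities of $\mathbf 1_Ke^{\scalar{\xi_1,x}}\mu_{\Sigma_1}$ and $\mathbf 1_Le^{\scalar{\xi_2,y}}\mu_{\Sigma_2}$. Both have barycenter $0$. Given $\xi\in\R^n$, put $H(z,t)=\mathbf 1_E(z)e^{\scalar{\xi,z}}\rho(t)$, where $E$ is the closure of $\frac{K+L}2$. Then
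\[
f(x)g(y)\le e^{\scalar{\xi_1-\xi,x}+\scalar{\xi_2-\xi,y}}H\Big(\frac{x+y}2,\scalar{x,y}\Big)^2 .
\]
Applying Theorem \ref{t:main} in the form of Remark \ref{r:linear} and minimizing over $\xi$ proves \eqref{e:concave} for $p=1/2$.

It follows that $p\mapsto\log\Phi((1-p)K+pL,\Sigma_1\sharp_p\Sigma_2)$ is midpoint concave on $[0,1]$. It is bounded by \eqref{e:lower}, hence concave, which proves \eqref{e:concave}.

If $\Sigma_2\le\Sigma_1$, then $\Sigma_1\sharp_s\Sigma_2\le\Sigma_1$ for all $s\ge0$. The function $s\mapsto\log\Phi(K,\Sigma_1\sharp_s\Sigma_2)$ is concave on $[0,\infty)$ by \eqref{e:concave}, and bounded below by \eqref{e:lower}. It is therefore non-decreasing, and we compare $s=0$ with $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BM}]
We may assume that $K$ and $L$ have positive measure. Being centered, they then contain $0$ in their interiors. Put
\[
a=\frac{1-\lambda}{1-p},\qquad b=\frac\lambda p,\qquad\tau=a^{1-p}b^p,\qquad E=(1-\lambda)K+\lambda L .
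\]
Then $\tau\le1$ by the AM-GM inequality, $(1-p)aK+pbL=E$, and
\[
(a^2\Sigma_1)\sharp_p(b^2\Sigma_2)=\tau^2\,\Sigma_1\sharp_p\Sigma_2\ge\tau^2\Gamma .
\]
By both parts of Lemma \ref{l:concave},
\[
\mu_{\Sigma_1}(K)^{1-p}\mu_{\Sigma_2}(L)^p=\Phi(aK,a^2\Sigma_1)^{1-p}\Phi(bL,b^2\Sigma_2)^p\le\Phi(E,\tau^2\Gamma)\le\mu_{\tau^2\Gamma}(E).
\]
Since $\rho$ is non-increasing, $\mu_{\tau^2\Gamma}(E)\le\tau^{-n}\mu_\Gamma(E)$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{Amm} B.~Ammari, Sharp Gaussian Brunn--Minkowski inequalities, arXiv:2611.22749.
\bibitem{AC} B.~Andrews and J.~Clutterbuck, Proof of the fundamental gap conjecture, J. Amer. Math. Soc. 24 (2011).
\bibitem{AKM} S.~Artstein-Avidan, B.~Klartag and V.~Milman, The Santal\'o point of a function, and a functional form of the Santal\'o inequality, Mathematika 51 (2004).
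\bibitem{Ball} K.~Ball, \emph{Isometric problems in $\ell_p$ and sections of convex sets}, PhD thesis, Cambridge, 1986.
\bibitem{CE} D.~Cordero-Erausquin, Santal\'o's inequality on $\mathbb C^n$ by complex interpolation, C. R. Math. Acad. Sci. Paris 334 (2002).
\bibitem{CFM} D.~Cordero-Erausquin, M.~Fradelizi and B.~Maurey, The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems, J. Funct. Anal. 214 (2004).
\bibitem{CR} D.~Cordero-Erausquin and L.~Rotem, Improved log-concavity for rotationally invariant measures of symmetric convex sets, Ann. Probab. 51 (2023).
\bibitem{EM} A.~Eskenazis and G.~Moschidis, The dimensional Brunn--Minkowski inequality in Gauss space, J. Funct. Anal. 280 (2021).
\bibitem{FGSZ} M.~Fradelizi, N.~Gozlan, S.~Sadovsky and S.~Zugmeyer, Transport-entropy forms of direct and converse Blaschke--Santal\'o inequalities, arXiv:2307.04393.
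\bibitem{FM} M.~Fradelizi and M.~Meyer, Some functional forms of Blaschke--Santal\'o inequality, Math. Z. 256 (2007).
\bibitem{HZ} B.-X.~Han and Z.-N.~Zhu, Sharp Poincar\'e interpolation along Wasserstein geodesics, arXiv:2607.10769.
\bibitem{KMW} Y.-H.~Kim, R.~J.~McCann and M.~Warren, Pseudo-Riemannian geometry calibrates optimal transportation, Math. Res. Lett. 17 (2010).
\bibitem{Kla} B.~Klartag, Marginals of geometric inequalities, Lecture Notes in Math. 1910, Springer, 2007.
\bibitem{KM} A.~V.~Kolesnikov and E.~Milman, Poincar\'e and Brunn--Minkowski inequalities on the boundary of weighted Riemannian manifolds, Amer. J. Math. 140 (2018).
\bibitem{Leh} J.~Lehec, A direct proof of the functional Santal\'o inequality, C. R. Math. Acad. Sci. Paris 347 (2009).
\bibitem{LS} G.~Li and I.~M.~C.~Salavessa, Mean curvature flow of spacelike graphs, Math. Z. 269 (2011); arXiv:0804.0783.
\bibitem{LSX} Y.~Liu, Q.~Sun and G.~Xiong, The centered logarithmic Brunn--Minkowski inequality, arXiv:2610.10152.
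\bibitem{Loe} G.~Loeper, Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna, Arch. Ration. Mech. Anal. 199 (2011).
\bibitem{McC} R.~J.~McCann, A convexity principle for interacting gases, Adv. Math. 128 (1997).
\bibitem{MNT} E.~Milman, S.~Nakamura and H.~Tsuji, Gaussian inequalities with different covariance matrices -- the Heterovariant Gaussian Brunn--Minkowski inequality, arXiv:2610.13596.
\bibitem{OAI} OpenAI, The logarithmic Brunn--Minkowski conjecture, preprint, 2026, github.com/openai/math.
\bibitem{Vil} C.~Villani, \emph{Optimal transport, old and new}, Springer, 2009.
\bibitem{WS} \emph{The weighted Santal\'o inequality via hyperbolic contractions}, arXiv:2612.13038.
\end{thebibliography}

\end{document}
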